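# The homogeneity problem for isoparametric hypersurfaces in irreducible compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which irreducible simply connected compact symmetric spaces of higher rank carry an inhomogeneous singular Riemannian foliation of codimension one. Apart from certain Lie groups, they are $Gr_2^+(\mathbb R^{4n})$, $SO(2n)/U(n)$, $SU(2n)/Sp(n)$ and $E_6/F_4$. On all remaining spaces this completes the classification of polar foliations. We also show that, with one exception, every codimension one foliation of a compact simple Lie group is pulled back from a rank one space or from one of these four families.

## 1. Introduction

Symmetric spaces are assumed compact, simply connected and irreducible. An *isoparametric foliation* means a singular Riemannian foliation of codimension one. It is polar, and its regular leaves are the equifocal hypersurfaces of Terng and Thorbergsson [TT]. A foliation is *homogeneous* if its leaves are the orbits of a group of isometries.

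**Previous results.** In rank one, polar foliations are classified. The case of spheres is the work of many authors (see [Mü, FKM, Chi]). Complex and quaternionic projective spaces were treated by Domínguez-Vázquez, Gorodski and Kollross [D, DG, DK], and the Cayley plane by Domínguez-Vázquez, Mendes and Radeschi [DMR].

In higher rank, nontrivial polar foliations of codimension at least two are hyperpolar, by Lytchak [L] and Wiesendorf [Wi]. They are therefore homogeneous, by Christ [Chr] and Ewert [E]. Kollross [K] classified the hyperpolar and cohomogeneity one actions.

As noted in [DMR], this leaves codimension one in higher rank. There one had the structure theory of [TT], restrictions on multiplicities [Tan], and inhomogeneous examples obtained by pull-back from rank one. To my knowledge, no classification was known for any family of irreducible spaces of higher rank.

**New results.** We write $Sp(n)$ for the compact symplectic group of rank $n$.

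**Theorem A.** *A symmetric space of rank at least two carries an inhomogeneous isoparametric foliation if and only if it is one of the following:*

(I) $Gr_2^+(\mathbb R^{4n})$ $(n\ge2)$, $\ SO(2n)/U(n)$ $(n\ge5)$, $\ SU(2n)/Sp(n)$ $(n\ge3)$, $\ E_6/F_4$;

(II) $SU(2n)$ *and* $Sp(2n)$ $(n\ge2)$, $\ Spin(2n)$ $(n\ge4)$, $\ Spin(7)$, $\ G_2$, $\ E_6$.

**Theorem B.** *Let $G$ be a compact simply connected simple Lie group of rank at least two. Every isoparametric foliation of $G$ is congruent either to the orbit foliation of the action $p\mapsto hph^T$ on $SU(3)$, or to the pull-back of an isoparametric foliation of a quotient $G/H$. This quotient is a round sphere, a projective space, or a space in list* (I). *The groups $E_7$ and $E_8$ carry no isoparametric foliation.*

Combining Theorem A with [L, Wi, Chr, E] gives the following.

**Corollary C.** *On a symmetric space of rank at least two outside lists* (I) *and* (II), *every polar foliation is homogeneous, and so is classified by* [K].

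This covers all complex and quaternionic Grassmannians of rank at least two, all real Grassmannians of rank at least three, $SU(n)/SO(n)$, $Sp(n)/U(n)$, and all higher rank symmetric quotients of exceptional groups except $E_6/F_4$. We do not classify all the inhomogeneous foliations of the spaces in (I).

**Outline.** We lift the foliation to $G$. Its normal vectors lie in one adjoint orbit, and it is defined by a matrix coefficient of the corresponding representation (§2). The Hopf algebra $H_*(\Omega G;\mathbb F_2)$ restricts that orbit to a short list (§3). Quadratic identities then force the matrix coefficient to factor, which produces the quotient $G/H$ (§4). Section 5 treats the remaining quotients, and §6 gives the examples.

## 2. The isoparametric function

An isoparametric foliation of a compact simply connected manifold has two singular leaves $M_\pm$, of codimensions $m_\pm+1\ge2$. The other leaves are tubes around both. The numbers $m_\pm$ are its *multiplicities*. Let $\theta$ be the distance from $M_+$, rescaled to have range $[0,\pi]$. Then $f=\cos\theta$ is smooth, and
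$$|\nabla f|^2=\kappa^2(1-f^2) \tag{1}$$
for a constant $\kappa$. Conversely, a nonconstant solution of (1) whose extremal sets have codimension at least two defines such a foliation [Wa].

In §§2–4 the ambient space is a group $G$ as in Theorem B, with a bi-invariant metric. We trivialize $TG$ by left translations. A weight $\nu\in\mathfrak t$ is the character $\exp Y\mapsto e^{i\langle\nu,Y\rangle}$. Let $V_\nu$ be the irreducible representation with highest weight $\nu$, let $v_\nu$ be a unit highest weight vector, and let $\mathcal E_\nu$ be the space of matrix coefficients. Simple roots are numbered as in Bourbaki, and $\rho$ is the half-sum of the positive roots.

Let $\Lambda\subset G\times\mathfrak g$ be the set of vectors of length $\kappa$ normal to the leaves. It is a compact connected manifold of dimension $\dim G$, invariant under the geodesic flow.

**Proposition 2.1.** *There is a dominant integral weight $\mu$ such that $\Lambda\subset G\times X$, where $X=\mathrm{Ad}(G)\mu=-X$. Moreover,*
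$$f\in\mathcal E_0\oplus\mathcal E_\mu,\qquad f^2\in\mathcal E_0\oplus\mathcal E_\mu\oplus\mathcal E_{2\mu},\qquad (m_++m_-)|\mu|^2=4\langle\rho,\mu\rangle. \tag{2}$$

*Proof.* Along a normal geodesic, the volume density of the leaves is
$$\det\Big(\cos t\sqrt R-\frac{\sin t\sqrt R}{\sqrt R}\,\mathcal S\Big),$$
where $R\ge0$ is the Jacobi operator and $\mathcal S$ the shape operator of a regular leaf. This entire function has exponential type, and on $\mathbb R$ it is real and of polynomial growth. It has no nonreal zeros, because $\sqrt R\cot t\sqrt R$ has definite imaginary part for $t\notin\mathbb R$. Its real zeros are the focal points, with orders $m_\pm$. By Hadamard's theorem it is a constant multiple of
$$\sin^{m_+}(\theta/2)\cos^{m_-}(\theta/2). \tag{3}$$
Hence $\Delta f=-\lambda f+\mathrm{const}$, with $\lambda=\kappa^2\big(1+\frac{m_++m_-}2\big)$. So $f$ is a constant plus finitely many nonzero terms $\mathrm{tr}(A_\nu p)\in\mathcal E_\nu$, all with the same value of $|\nu+\rho|$.

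Suppose that an invariant polynomial $P$ of degree $2k$ has a constant value $P_0$ on the vectors in $\Lambda$. We claim that $P(\nu)=P_0$ for every $\nu$ that occurs. The identity $P(\nabla f)=P_0(1-f^2)^k$ extends to $G_{\mathbb C}$ and is preserved by translations. As $t\to\infty$,
$$e^{-t\langle\nu,\nu+\rho\rangle}f\big(a\exp(-it(\nu+\rho))\,b\big)\longrightarrow\psi(a)=\langle bA_\nu av_\nu,v_\nu\rangle$$
locally uniformly in $a\in G_{\mathbb C}$. Choose $b$ with $\psi\ne0$. In the limit, $P(\nabla\psi)=P_0(-\psi^2)^k$. Since $\psi$ is an eigenfunction of the Borel subgroup, $\nabla\psi/\psi-i\nu$ lies in the nilradical of the Borel subalgebra. This proves the claim.

Taking $P=|\cdot|^2$ gives $|\nu|=\kappa$. For $(p,\xi)\in\Lambda$, the function $f(p\exp t\xi)$ has frequency $\kappa^2$. By the Cauchy–Schwarz inequality, $\xi$ is conjugate to one of the finitely many $\nu$. As $\Lambda$ is connected, all such $\xi$ are conjugate to a single weight $\mu$. Clearly $X=-X$. The claim, applied to all invariant polynomials of even degree, now gives $\nu=\mu$ for every $\nu$.

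Thus $\lambda=|\mu|^2+2\langle\rho,\mu\rangle$, which is the last formula in (2). By (1), some monic quadratic polynomial in $f$ is an eigenfunction of $-\Delta$ with eigenvalue $2\lambda+2\kappa^2$. This is the Casimir value of $V_{2\mu}$, and all other constituents of $V_\mu\otimes V_\mu$ have smaller Casimir value. ∎

Let $\omega$ be the Kirillov form on $X$, and define $\Psi:G\times X\to X\times X$ by $\Psi(p,\xi)=(\mathrm{Ad}_p\xi,\xi)$. The next lemma is an analogue of the Lagrangian Gauss map of a hypersurface in a sphere.

**Lemma 2.2.** *We have $\Lambda=\Psi^{-1}(L)$, where $L$ is a compact connected Lagrangian submanifold for $\omega\oplus(-\omega)$. For $(p,\xi)\in\Lambda$ and $Y$ in the centralizer $\mathfrak g_\xi$,*
$$f(p\exp Y)=\cos\big(\pm\theta(p)+\langle\xi,Y\rangle\big). \tag{4}$$
*If $p$ lies on a regular leaf, then $L$ is transverse to the graph of $\mathrm{Ad}_p$ at $\Psi(p,\xi)$.*

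*Proof.* On the regular set put $\xi=\pm\nabla\theta$, and let $B$ be the Hessian of $\pm\theta$. Then $d\xi(Y)=BY-\frac12[Y,\xi]$ is tangent to $X$. So $B$ takes values in $\mathfrak g_\xi^\perp$, and by symmetry it vanishes on $\mathfrak g_\xi$. Therefore $\xi$ is constant along the integral curves of the distribution $\mathfrak g_\xi\cap\xi^\perp$, which is tangent to the leaves.

Together with invariance under the geodesic flow, this proves (4) and shows that $\Lambda$ is a union of fibres $pG_\xi\times\{\xi\}$ of $\Psi$. The tangent space of $L$ consists of the vectors
$$\big(\mathrm{Ad}_p(BY+\tfrac12[Y,\xi]),\ BY-\tfrac12[Y,\xi]\big),\qquad Y\in\mathfrak g_\xi^\perp .$$
It is Lagrangian because $B$ is symmetric, and it is visibly transverse to the graph. ∎

In the rest of this section and in §3, we translate the foliation so that $\theta(e)/\pi$ is irrational. We choose the Weyl chamber so that $\mu=-\nabla\theta(e)$. Let $\mathfrak n\cong T_\mu X$ be the sum of the root spaces with $\langle\alpha,\mu\rangle>0$, and let $G'$ be the semisimple part of $G_\mu$.

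**Lemma 2.3.** *On a simple factor of $G'$ of type $A_k$, $D_5$, $E_6$ or $D_7$, the polynomial $\mathrm{tr}_{\mathfrak n}Y^q$ vanishes, where $q=3,5,5,7$ respectively.*

*Proof.* By (4), $G'$ lies in a regular leaf. So the graphs of its elements on $\mathfrak n$ are all transverse to $T_{(\mu,\mu)}L$. The Lagrangian subspaces transverse to a fixed one form a contractible set. With $r=\dim_{\mathbb C}\mathfrak n$, the composition
$$G'\to U(r)\hookrightarrow U(2r)\to U(2r)/O(2r)$$
is therefore null-homotopic. For odd $q$, the map $U(r)\to U(2r)/O(2r)$ is injective on $\pi_{2q-1}\otimes\mathbb Q$. Hence $\mathrm{tr}_{\mathfrak n}Y^q$ is a decomposable invariant polynomial. In the listed cases there are no invariants of smaller odd degree, so it is zero. ∎

The *cubic index* of a representation of $SU(k)$, $k\ge3$, is the ratio of its $\mathrm{tr}\,Y^3$ to that of $\mathbb C^k$. It equals $k+4$ for $S^2$ and $\binom{k-3}{p-1}-\binom{k-3}{p-2}$ for $\Lambda^p$. It changes sign under duality.

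## 3. The type of the normal vector

Put $I=\{i:\langle\mu,\alpha_i\rangle>0\}$. Since $X=-X$, this set is invariant under the duality involution $i\mapsto i^*$.

**Theorem 3.1.** *Up to isomorphism, $(G,I)$ appears in Table 1.*

**Table 1.** The last column is used in §4. We write $\mathrm{EIII}=E_6/Spin(10)U(1)$ and $\mathrm{EVII}=E_7/E_6U(1)$.

| Row | $G$ | $I$ | $G/H$ |
|---|---|---|---|
| 1 | $Spin(n)$, $n\ge5$; $Spin(7)$; $G_2$ | $\{1\}$; $\{3\}$; $\{1\}$ | $S^{n-1}$; $S^7$; $S^6$ |
| 2 | $SU(n)$, $n\ge3$ | $\{1,n-1\}$ | $\mathbb CP^{n-1}$ |
| 3 | $Sp(n)$, $n\ge3$; $F_4$ | $\{2\}$; $\{4\}$ | $Gr_k(\mathbb H^n)$; $\mathbb OP^2$ |
| 4 | $Spin(2n)$, $n\ge4$ | $\{2\}$ | $Gr_2^+(\mathbb R^{2n})$ or $SO(2n)/U(n)$ |
| 5 | $E_6$; $E_7$; $E_8$ | $\{2\}$; $\{1\}$; $\{8\}$ | EIII; EVII; none |
| 6 | $SU(2n)$, $n\ge3$ | $\{2,2n-2\}$ | $Gr_2(\mathbb C^{2n})$ or $SU(2n)/Sp(n)$ |
| 7 | $E_6$ | $\{1,6\}$ | EIII or $E_6/F_4$ |

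### 3.1. A homomorphism on loop space homology

In this section, coefficients are in $\mathbb F_2$. For a dominant coweight $Z$, let $\beta_Z$ be the class of the affine Schubert variety $\overline{Gr_Z}\subset\Omega G_{\rm ad}$, translated to the identity component $\Omega G$. It has degree $4\langle\rho,Z\rangle$. We use two standard facts [BS, Ma].

First, $\beta_Z\beta_{Z'}=\beta_{Z+Z'}$, since the convolution map is birational.

Second, for $Z$ in the coroot lattice, $\beta_Z$ is represented by the Bott–Samelson manifold $\Gamma_Z$ of the geodesic $\gamma(t)=\exp(2\pi tZ)$. Let $0=s_0<s_1<\dots<s_{l+1}=1$ be the conjugate times, which are rational. Then $\Gamma_Z$ consists of the loops equal to $\mathrm{Ad}(k_0\cdots k_j)\gamma$ on $[s_j,s_{j+1}]$, where $k_j$ centralizes $\gamma(s_j)$.

Write $\beta_i$ for the class of the $i$th fundamental coweight. If $2\rho=\sum r_i\alpha_i$, then $\deg\beta_i=2r_i$. The following proposition is motivated by Peterson's description of $H_*(\Omega G)$ in terms of flag manifolds.

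**Proposition 3.2.** *There is a surjective graded ring homomorphism $\varphi:H_*(\Omega G)\to\mathbb F_2[t]$, with $\deg t=2d$, such that:*

(a) *$\varphi\circ Sq^k_*=0$ for every $k>0$;*

(b) *$\varphi(\beta_i)\ne0$ for $i\in I$, and so $d\mid r_i$ for $i\in I$;*

(c) *if $|I|=1$, then $\varphi(\beta_i)=0$ for $i\notin I$.*

*Proof.* Put $m=m_++m_-$, and let $\mathcal P$ be the space of paths from $e$ to $M_+$. The critical points of the energy are normal geodesics. They are nondegenerate, with the distinct indices $km$ and $km+m_-$ for $k\ge0$. So every Betti number of $\mathcal P$ is at most one. Appending the shortest path from $e$ to $M_+$ gives an $\Omega G$-equivariant map $j:\Omega G\to\mathcal P$.

*Crossing classes.* Evaluation at times $t_1\le\dots\le t_{2k}$ gives a map $\mathcal P\times\Delta^{2k}\to G^{2k}$. On $\mathcal P\times\partial\Delta^{2k}$ it misses $(M_+\times M_-)^k$. Pull back the Thom class of this submanifold and integrate over the simplex. We obtain $c_k\in H^{km}(\mathcal P)$, which counts paths that meet $M_+,M_-,\dots,M_+,M_-$ in this order. Along a loop that is counted, $\theta$ has total variation at least $2\pi k$.

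Let $Z$ be a positive multiple of $\mu$ in the coroot lattice, and put $k=\langle\mu,Z\rangle$. By (2), $\dim\Gamma_Z=km$. We claim that
$$\langle c_k,j_*\beta_Z\rangle=1. \tag{5}$$
All loops in $\Gamma_Z$ have length $2\pi k/|\mu|$. A counted loop must therefore start in the direction $\mu$ and consist of minimizing normal arcs, joined on $M_\pm$ at irrational times. It can break only at rational times, so it equals $\gamma$.

If this intersection were not transverse, there would be a nonzero $J\in T_\gamma\Gamma_Z$ tangent to $M_\pm$ at all crossing times. (Note that $J\perp\gamma'$.) Its index form is zero, because length is constant on $\Gamma_Z$. This index form is the sum of the index forms of the minimizing arcs with their end conditions, and each of those is nonnegative. So on each arc $J$ is a Jacobi field satisfying the natural boundary conditions. It vanishes on the first arc, since $e$ is not a focal point. It has no breaks, since each $s_j$ with $0<s_j<1$ is interior to an arc. Hence $J=0$, and (5) follows.

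*The quotient.* The kernel of $j_*$ is an ideal and a coideal. Thus $R=H_*(\Omega G)/\ker j_*$ is a connected commutative Hopf algebra whose graded pieces have dimension at most one. By (5), applied to all multiples of $Z$, the class $\beta_Z$ is not nilpotent in $R$.

By Borel's theorem, $R$ is a tensor product of polynomial and truncated polynomial algebras. The dimension bound shows that exactly one factor is polynomial. Dividing by the nilradical defines $\varphi$. The total dual Steenrod square is a ring endomorphism preserving $\ker j_*$ and the nilradical. It fixes $t$ for degree reasons, which proves (a). Since $\beta_Z$ is a product of positive powers of the $\beta_i$ with $i\in I$, we get (b).

For (c), the sum of the roots in $\mathfrak n$ is a multiple of $\mu$, and by (2) it equals $m\mu/2$. Let $Z$ be a sufficiently divisible multiple of a fundamental coweight not in $I$. Then $k=4\langle\rho,Z\rangle/m$ exceeds $\langle\mu,Z\rangle$, and $c_k$ spans $H^{km}(\mathcal P)$ by (5). Along loops in $\Gamma_Z$ we have $|\dot\theta|\le2\pi\langle\mu,Z\rangle$, so none of them is counted. Hence $j_*\beta_Z=0$. ∎

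We will use the following consequence of (b) and (c): *if a foliation has the same $\varphi$ as a model foliation with $I=\{i\}$, then it too has $I=\{i\}$.*

### 3.2. Proof of Theorem 3.1

**The group $SU(n)$.** The homology is generated by the classes $b_j=[\mathbb CP^j]$, $j<n$, and $Sq_*^{2i}b_{j+i}=\binom ji b_j$ [B]. So $\varphi(b_d)=t$. By (a), $2d\ge n$, and $d$ is even unless $d=n-1$.

We have $\beta_k=\det(b_{n-k+i-j})_{1\le i,j\le k}$, where $b_j=0$ for $j\ge n$. For $k\le n/2$, its image under $\varphi$ is nonzero only if $d=n-k$. Thus $I=\{k,n-k\}$ with $k=n-d$. If $k\ge3$, the first factor $SU(k)$ of $G'$ has cubic index $n-k$ on $\mathfrak n$, contrary to Lemma 2.3. If $k=2$, then $n$ is even. This gives rows 2 and 6, and the case $Spin(6)$ of row 1.

**The group $Spin(n)$, with $n=5$ or $n\ge7$.** Put $q=n-2$. By Bott [B], the homology is generated by that of the complex quadric $Q_q$. Let $\tau_j$ be the class of a $j$-dimensional subquadric. Let $\sigma_j$, $j<q/2$, be the classes of linear subspaces, with $\sigma_0=1$. For even $q$, let $\sigma',\sigma''$ be the two classes of maximal linear subspaces. Then $\tau_j=0$ for $j<q/2$, and Bott's relations read
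$$\sigma_j^2=\sum_{i<j}\sigma_i\tau_{2j-i}\quad(0<j<q/2),\qquad \sigma'\sigma''=\sum_{i<q/2}\sigma_i\tau_{q-i}. \tag{6}$$
Wu's formula gives $Sq_*^2\tau_{2j+1}=\tau_{2j}$. So $\varphi(\tau_{2j})=0$ for $2j<q$. Now (6) implies that either $d=q/2$, or $d$ is odd and $d>q/2$. In the second case $d$ determines $\varphi$.

* Suppose $1\in I$, so that $\varphi(\tau_q)\neq0$. If $q$ is odd, then $d=q$. If $q$ is even, then (6) gives $\varphi(\sigma')=\varphi(\sigma'')=t$. So $\varphi$ is unique. Comparison with the pull-back of the distance spheres of $S^{n-1}$ gives $I=\{1\}$. For $n=5$ we always have $d=3$, so the same comparison applies.
* Suppose $\min I=2$ and $n\ge7$. Then $d\mid 2(q-1)$, which forces $d=q-1$ to be odd. Thus $n$ is even and $\varphi$ is unique. The model $f(p)=\langle Jpe_1,pe_2\rangle$, with $J$ an orthogonal complex structure on $\mathbb R^n$, gives $I=\{2\}$.
* Otherwise the factor of $G'$ containing the first node is $SU(k)$, with $3\le k\le n/2$. Its cubic index on $\mathfrak n$ is $(n-2k)+(k-4)$. This vanishes only for $(n,k)=(7,3)$ and $(8,4)$. Both lie in row 1, the second by triality.

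**The group $Sp(n)$, $n\ge3$.** The homology is polynomial on generators $z_j$ of degree $2j$, for $j=1,3,\dots,2n-1$. So $d$ is odd. The Steenrod squares in $H^*(Sp(n))$ give $Sq_*^{2d-2}z_{2d-1}\equiv z_d$ modulo decomposables for $1<d\le n$. The value $d=1$ is excluded by restriction to $Sp(2)=Spin(5)$. Hence $d>n$, and so $d\nmid r_1=2n$.

If $\min I=k\ge3$, the cubic index of $SU(k)$ is $(2n-2k)+(k+4)\ne0$. Therefore $2\in I$ and $d=2n-1$, which determines $\varphi$. Comparison with the distance spheres of $\mathbb HP^{n-1}$ gives $I=\{2\}$.

**The exceptional groups.** By Kono and Kozima [KK], $H_*(\Omega G)$ is the tensor product of an exterior algebra and a polynomial algebra. The number $d$ is half the degree of a polynomial generator.

| $G$ | Half-degrees of polynomial generators | $r_1,r_2,\dots$ |
|---|---|---|
| $G_2$ | 2, 5 | 10, 6 |
| $F_4$ | 2, 5, 7, 11 | 16, 30, 42, 22 |
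| $E_6$ | 2, 4, 5, 7, 8, 11 | 16, 22, 30, 42, 30, 16 |
| $E_7$ | 5, 7, 8, 9, 11, 13, 17 | 34, 49, 66, 96, 75, 52, 27 |
| $E_8$ | 8, 11, 13, 14, 17, 19, 23, 29 | 92, 136, 182, 270, 220, 168, 114, 58 |

Index the generators by degree. The relation $Sq^2_*b_{10}=b_4^2$ excludes $d=2$. For $F_4$, the relation $Sq^8_*b_{22}\equiv b_{14}$ modulo decomposables excludes $d=7$ [KK]. By (b), the candidates not in Table 1 are:

* for $F_4$, the set $\{2\}$;
* for $E_6$, the sets $\{4\}$ and $\{3,5\}$;
* for $E_7$, the sets $\{i\}$ with $i\ge2$;
* for $E_8$, the sets $\{i\}$ with $i\neq4,8$, and $\{2,6\}$ and $\{3,6\}$.

Consider a subgroup $SU(3)$ given by two adjacent nodes of $E_6$, $E_7$ or $E_8$. Its standard representation occurs in $\mathfrak g_{\mathbb C}$ exactly 9, 15 or 27 times. If the subgroup lies in a factor $SU(k)$ of $G'$, then $k-3$ of these copies lie in $(\mathfrak g_\mu)_{\mathbb C}$, and the others lie in $\mathfrak n\oplus\mathfrak n^*$. For odd $k$, the cubic index of $\mathfrak n$ is therefore odd. This excludes every candidate with a factor $A_2$, $A_4$ or $A_6$. The remaining candidates are these:

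| $(G,I)$ | Factor of $G'$ | Nontrivial part of $\mathfrak n$ |
|---|---|---|
| $F_4,\{2\}$ | $A_2$ | $2S^2+(S^2)^*$, of cubic index 7 |
| $E_7,\{3\}$ | $A_5$ | $2\Lambda^2+\Lambda^4$, of cubic index 2 |
| $E_8,\{2\}$ | $A_7$ | $\Lambda^1+\Lambda^3+\Lambda^6$, of cubic index 2 |
| $E_7,\{6\}$ | $D_5$ | $2\cdot\mathbf{16}+\mathbf{10}$ |
| $E_7,\{7\}$ | $E_6$ | $\mathbf{27}$ |
| $E_8,\{7\}$ | $E_6$ | $2\cdot\mathbf{27}+\mathbf{27}^*$ |
| $E_8,\{1\}$ | $D_7$ | $\mathbf{64}+\mathbf{14}$ |

Each contradicts Lemma 2.3, because the relevant odd trace is nonzero on $\mathbf{16}$, $\mathbf{27}$ and $\mathbf{64}$. ∎

## 4. Factorization

We now have $I=\{i,i^*\}$, possibly with $i=i^*$. Put $g=\langle\mu,\alpha_i^\vee\rangle$ and $V=V_\mu$. Write $f(p)=c+\mathrm{tr}(Ap)$ with $A\in\mathrm{End}\,V$. For $a,b\in G_{\mathbb C}$ and $v\in V_\nu$, define
$$F(a,b)=\langle Aav_\mu,bv_\mu\rangle,\qquad F_v(a)=\langle av_\nu,v\rangle .$$
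Restricted to $G\times G$, the modulus $|F|$ descends to $X\times X$.

**Lemma 4.1.** *The function $|F|$ attains its maximum at every point of $L$.*

*Proof.* For $p,b\in G$, the periodic trigonometric polynomial $f(p\exp t\,\mathrm{Ad}_b\mu)$ has top frequency at most $|\mu|^2$. The coefficient of that frequency is $F(pb,b)$. Averaging over shifts by $2\pi/|\mu|^2$ and using $|f|\le1$ gives $|F|\le\frac12$. Equality holds along normal geodesics. ∎

Call $w\in V$ *linear* if, up to a constant,

* $F_w=F_s^g$ with $s\in V_{\omega_i}$, when $i=i^*$;
* $F_w=(F_sF_{\bar s})^g$ with $s\in V_{\omega_i}$ and $\bar s\in V_{\omega_{i^*}}$ its conjugate, when $i\ne i^*$ and $G\ne SU(3)$;
* $F_w=F_s^g$ with $s\in\mathfrak g_{\mathbb C}$, when $G=SU(3)$.

We need a lemma about the Hermitian Jordan triples $M_3(\mathbb C)$, $\Lambda^2\mathbb C^{2r}$ $(r\ge3)$ and $\mathbb C^{27}$. They are the isotropy representations of Hermitian symmetric spaces with root system $C_r$, where $r=3$ in the first and last cases. The short roots have multiplicity $a=2,4,8$ respectively. Tripotents play the role of partial isometries. Let $\mathcal Y$ be the manifold of ordered pairs $(x,y)$ of orthogonal minimal tripotents, each taken up to phase. It has dimension $2a(2r-3)$.

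**Lemma 4.2.** *Let $s\ne0$. Suppose that the maximum set of $|\langle s,x\rangle\langle s,y\rangle|$ on $\mathcal Y$ has dimension at least $a(2r-3)$. Then $s$ has rank one, or all its singular values are equal.*

*Proof.* Let $\lambda_1\ge\dots\ge\lambda_r$ be the singular values, and assume $\lambda_2>0$. Choose phases making both factors nonnegative. Their sum is at most $\lambda_1+\lambda_2$. So their product is at most $(\lambda_1+\lambda_2)^2/4$, and this value is attained.

At a maximum, $x+y$ therefore maximizes $\mathrm{Re}\langle s,\cdot\rangle$ among tripotents of rank two. These maximizers form one orbit of the stabilizer of $s$. Its dimension is $a$ times the number of pairs $k\le2<l$ with $\lambda_k=\lambda_l$. The decompositions of a rank two tripotent as $x+y$ form a sphere $S^a$. The total dimension reaches $2a(r-2)+a$ only if all the $\lambda_k$ are equal. ∎

**Proposition 4.3.** *Either the foliation is the exceptional one on $SU(3)$ in Theorem B, or*
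$$f(p)=c+\langle pw,v\rangle$$
*with $v,w\in V$, at least one of which is linear.*

*Proof.* Let $Y_i$ be the left-invariant derivative in $a$ along the root vector of $-\alpha_i$. Let $Y_i'$ be the corresponding antiholomorphic derivative in $b$. The orbits of $Y_i$ close up to curves in $X$, which we call *$i$-lines*. On an $i$-line, $F$ is a binary form of degree $g$.

Since $f$ is real, $A$ commutes with the equivariant antilinear structure of $V$. That structure acts on $X$ by $\xi\mapsto-\xi$ and exchanges $i$-lines with $i^*$-lines. We refer to this symmetry as *reality*.

The coordinate ring of $G_{\mathbb C}\times G_{\mathbb C}$ is factorial. Each irreducible factor of $F$ is semi-invariant, and so has a degree along each family of lines. We make two observations.

(i) *If $Y,\tilde Y$ are two distinct commuting operators among the $Y_i,Y_i'$ with $i\in I$, and $Y\tilde Y\log F=0$, then no irreducible factor $P$ has positive degree along both.* Indeed, the absence of a double pole shows that $P$ divides $YP$ or $\tilde YP$. These operators are locally nilpotent, so that derivative is zero.

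(ii) *If $F$ is a $g$th power of a linear form on every line of one family, then exactly one irreducible factor has positive degree along that family. It has degree one and multiplicity $g$.* This holds because a generic line is transverse to the reduced zero divisor, by Kleiman's theorem.

*The quadratic identities.* Put $j=i^*$. Consider $\nu=2\mu-k\alpha_i-l\alpha_j$ with $0\le k,l\le g$ and $(k,l)\ne(0,0)$. We allow $l>0$ only when $i$ and $j$ are distinct and nonadjacent. By the Clebsch–Gordan formula, $V_\nu$ occurs exactly once in $V\otimes V$. Also $\nu\neq0,\mu,2\mu$. By (2), the compression of $A\otimes A$ to $V_\nu$ is zero. Thus
$$\langle(A\otimes A)av_\nu,bv_\nu\rangle=0\quad\text{for all }a,b. \tag{$T_{kl}$}$$
The left side is the classical transvectant of $F$ with itself, of order $k$ along $i$-lines and order $l$ along $j$-lines, in both $a$ and $b$.

Put $\phi=\log F$. Then $(T_{10})$ says $Y_iY_i'\phi=0$, and likewise $Y_jY_j'\phi=0$. So on a product of two $i$-lines, $F$ is a product of two binary forms. If $g\ge2$, then $(T_{20})$ says that the product of their Hessians vanishes. One of the two Hessians then vanishes identically on $G_{\mathbb C}\times G_{\mathbb C}$. Inversion of $G$ exchanges the two variables, so we may assume it is the one in $b$. By reality, (ii) applies to both $Y_i'$ and $Y_j'$. For $g=1$ this is automatic.

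*The case $G\ne SU(3)$.* If $i\ne j$, these nodes are nonadjacent, and $(T_{11})$ reduces to
$$(Y_iY_j\phi)(Y_i'Y_j'\phi)+(Y_iY_j'\phi)(Y_jY_i'\phi)=0. \tag{7}$$
Restrict to a product of four lines, with coordinates $x,y,x',y'$. The four factors in (7) depend only on $(x,y)$, $(x',y')$, $(x,y')$ and $(y,x')$ respectively. If the two products were nonzero, then $\phi_{xy}$ would be a function of $x$ times a function of $y$. This is impossible, since a nonzero $\phi_{xy}$ has a pole along a factor of $F$ involving both variables. So both products vanish, and reality gives $Y_iY_j'\phi=Y_jY_i'\phi=0$.

Whether or not $i=j$, we now have $YY'\phi=0$ for $Y\in\{Y_i,Y_j\}$ and $Y'\in\{Y_i',Y_j'\}$. The same holds if $Y$ or $Y'$ lies in the parabolic subalgebra stabilizing $\mathbb Cv_\mu$. These elements generate $\mathfrak g_{\mathbb C}$, so all mixed derivatives of $\phi$ vanish. Hence $F=F_v(a)\overline{F_w(b)}$ and $f=c+\langle pw,v\rangle$.

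By (ii), $F_w=F_s^g$ with $s\in V_{\mu/g}$. If $i=j$, or if $F_s$ is reducible, then $w$ is linear. Suppose instead that $i\ne j$ and $F_s$ is irreducible. By (i) and (7), $F_v$ is the product of a factor of weight $g\omega_i$ and its conjugate. For $g=1$, this says that $v$ is linear.

Let $g\ge2$. On a generic product of an $i$-line and a $j$-line, $F_s$ is a nondegenerate bilinear form. In suitable coordinates, $F_w$ then represents the invariant pairing on $S^g\mathbb C^2$. Its tensor square is nondegenerate on every summand of $S^g\otimes S^g$, so its $(2,2)$-transvectant is nonzero. Now $(T_{22})$ forces the product of the Hessians of the two factors of $F_v$ to vanish. By reality and (ii), $v$ is linear.

*The case $G=SU(3)$.* If no irreducible factor of $F$ involves both $a$ and $b$, then $F=F_v\overline{F_w}$, and $w$ is linear by (ii).

Otherwise (i), (ii) and reality show that $F$ is the $g$th power of a product of two conjugate irreducible factors. One has degree one along $Y_2$ and $Y_1'$, and the other has degree one along $Y_1$ and $Y_2'$. Write points of $X$ as pairs of orthogonal lines in $\mathbb C^3$. Then
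$$|F|=|s(x_3,y_1)\,s(x_1,y_3)|^g$$
for a bilinear form $s$ of rank at least two. By Lemmas 4.1 and 4.2, $s$ is a multiple of a unitary matrix. After a translation, $f$ is therefore invariant under $p\mapsto hph^T$. This action has cohomogeneity one [K]. ∎

**Proposition 4.4.** *If $w$ (or $v$) is linear and $H$ is the identity component of its stabilizer, then $G/H$ appears in the last column of Table 1, in the row of $(G,I)$.*

*Proof.* On $X$, the function $-\log|F_v|$ is strictly plurisubharmonic where it is finite. So the maximum set of $|F_v|$ has dimension at most $\dim_{\mathbb C}X$. By Lemma 4.1,
$$\text{the maximum set of }|F_w|\text{ has dimension at least }\dim_{\mathbb C}X. \tag{8}$$
Let $s$ be as in the definition of linearity. If $i=i^*$ or $G=SU(3)$, reality allows us to take $s$ real. All the subgroups found below are maximal connected subgroups, so it suffices to compute the stabilizer of the line through $s$.

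*Row 1, and row 2 with $n\ge4$.* The group $G$ is transitive on the possible lines through $s$, and the result is immediate.

*Row 3.* Here $s$ is a traceless Hermitian $n\times n$ matrix over a division algebra $\mathbb F$ of dimension $a=4$ or $8$, with $n=3$ if $a=8$. The orbit $X$ is the space of oriented closed geodesics of $\mathbb FP^{n-1}$, and $\dim_{\mathbb C}X=a(n-1)-1$. The function $|F_s|$ measures the oscillation of the height function $s$ along the geodesic.

Let the extreme eigenvalues of $s$ have multiplicities $k$ and $l$. The geodesics joining the two extremal sets form a family of dimension $a(k+l-1)-1$. By (8), $k+l=n$, as required.

*Rows 4 and 5, and $SU(3)$.* Here $s\in\mathfrak g$, and we may take it dominant. Let $\delta$ be the highest root. The roots of $\mathfrak n$ are $\delta$ and some number $k$ of pairs $\{\alpha,\delta-\alpha\}$. The orbit $X$ consists of the oriented planes in the long root subalgebras $\mathfrak{su}(2)$. The function $|F_s|$ is proportional to the length of the projection of $s$ to the plane.

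A maximizing plane contains a point of $\mathrm{Ad}(G_s)\delta$, and each such point lies in a circle of planes. So the maximum set has dimension at most
$$1+2\,\#\{\alpha\text{ a root of }\mathfrak n:\langle\alpha,s\rangle=0\}.$$
Since $\langle\delta,s\rangle>0$ and $\dim_{\mathbb C}X=2k+1$, condition (8) forces exactly one root in each pair to vanish on $s$. The roots of $\mathfrak n$ generate the root lattice. Hence $s/\langle\delta,s\rangle$ is a minuscule coweight, and $G/H$ is Hermitian symmetric.

*Rows 6 and 7.* Here $X=\mathcal Y$ for $\Lambda^2\mathbb C^{2n}$ or $\mathbb C^{27}$, and Lemma 4.2 gives the two listed possibilities. ∎

## 5. Foliations of symmetric quotients

Let $M=G/K$ be a symmetric space with $G$ simple, and pull an isoparametric foliation of $M$ back to $G$. Since $\dim V^K\le1$, we have $f=c+\langle pw,v\rangle$ with $w$ fixed by $K$. By Proposition 4.3, $v$ or $w$ is linear.

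**Lemma 5.1.** *If $v$ is linear, the foliation is the orbit foliation of the connected stabilizer $H$ of $v$.*

*Proof.* The group $H$ preserves $f$, so it suffices to show that $H\times K$ has cohomogeneity at most one on $G$. If $G/H$ is $G_2/SU(3)$ or $Spin(7)/G_2$, every symmetric subgroup of $G$ acts on this sphere with cohomogeneity at most one.

In all other cases $H$ is symmetric, so $H\times K$ is a Hermann action. Let $p\exp\mathfrak a$ be the flat section through a generic point. Then $\xi=\nabla\theta(p)$ lies in $\mathfrak a$, and $f$ is given on the section by (4). So the linear part of the Weyl group of the action preserves $\mathbb R\xi$. This group is irreducible because $G$ is simple [E]. Hence $\dim\mathfrak a=1$. ∎

If $w$ is linear, then $M$ itself appears in Table 1, in the row of $I$. We now treat the entries of that table which have higher rank and are not in list (I).

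Identify $T_qM$ with the space $\mathfrak p_q\subset\mathfrak g$ of infinitesimal transvections at $q$. Since $X\cap\mathfrak p_{eK}$ is a single $K$-orbit, we have $L=L_1\times(X\cap\mathfrak p_{eK})$ for a compact connected Lagrangian $L_1\subset X$. The normal vectors of length $|\mu|$ form the manifold
$$\Lambda_M=\{(q,\eta):\eta\in L_1\cap\mathfrak p_q\}.$$
So $L_1$ determines the foliation. The projection $\Lambda_M\to L_1$ is a submersion with fibres $G_\eta\cdot q$. Computing the kernel of the differential of $\Lambda_M\to M$ shows that the normal space of the leaf at $q$ is
$$\nu_q=\mathbb R\eta\oplus(T_\eta L_1\cap\mathfrak p_q). \tag{9}$$

**Proposition 5.2.** *Row 5 of Table 1 does not occur.*

*Proof.* By §4, such a foliation is pulled back from $M=\mathrm{EIII}$ or $\mathrm{EVII}$. Each regular leaf submerses onto $L_1$. The components of the fibres are the orbits $P$ of the semisimple part of $G_\eta$, so their real normal bundle in $M$ is trivial.

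Since $\eta$ is a multiple of a minimal tripotent, $P$ is $\mathbb CP^5$ or the quadric $Q_{10}$. We have
$$\mathfrak g_{\mathbb C}=\mathfrak{sl}_2\oplus\mathfrak g'_{\mathbb C}\oplus(\mathbb C^2\otimes U),$$
where $U$ is $\Lambda^3\mathbb C^6$ or a half-spin representation of $Spin(12)$. The normal bundle of $P$ is a trivial complex line plus an eigenbundle of the complex structure of $P$ acting on $U$.

Let $\ell$ be the tautological bundle of $\mathbb CP^5$, and put $\mathcal Q=\mathbb C^6/\ell$. For EIII, the eigenbundle is, up to conjugation,
$$\ell\otimes\Lambda^2\mathcal Q=15\ell-6\ell^2+\ell^3.$$
Put $y=\ell_{\mathbb R}-2\in KO(\mathbb CP^5)$. Then $(\ell^2)_{\mathbb R}=y^2+4y+2$ and $(\ell^3)_{\mathbb R}=y^3+6y^2+9y+2$. So the eigenbundle has reduced real class $y^3$. But $KO(\mathbb CP^5)=\mathbb Z[y]/(2y^3,y^4)$ [F], so $y^3\ne0$. This is a contradiction.

For EVII, choose $SU(6)\subset Spin(12)$ so that $U=\Lambda^{\rm odd}\mathbb C^6$, and restrict to the corresponding $\mathbb CP^5\subset Q_{10}$. The eigenbundle becomes $\ell\oplus(\ell\otimes\Lambda^2\mathcal Q)\oplus\mathcal Q^*$. Its reduced real class is again $y^3$. ∎

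**Proposition 5.3.** *Every isoparametric foliation of $Gr_k(\mathbb H^n)$, $2\le k\le n-2$, is the orbit foliation of a conjugate of $Sp(1)Sp(n-1)$.*

*Proof.* By Theorem 3.1, all nonzero normal vectors at $E$ are rank one maps $E\to E^\perp$. Write such a map as $u\wedge y=yu^*-uy^*$. A real vector space of rank one maps has a common kernel or a common image.

If every normal space had both, then every broken normal geodesic would stay in one projective line $\mathbb HP^1\subset M$. This is impossible, because such paths connect any two points [L, §3]. Using the duality $E\mapsto E^\perp$, we may therefore assume that
$$E=u\mathbb H\oplus E',\qquad \nu_E=u\wedge Y,$$
where the real subspace $Y\subset E^\perp$ is not contained in a quaternionic line.

Fix $0\ne y\in Y$, scaled so that $\eta=u\wedge y\in L_1$. Let $W$ be the quaternionic orthogonal complement of $u$ and $y$, and set
$$B=\{z\in(u\mathbb H)^\perp:u\wedge z\in\mathbb R\eta\oplus T_\eta L_1\}.$$
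For $E''\in Gr_{k-1}(W)$, the point $q=u\mathbb H\oplus E''$ lies on the same leaf as $E$, by (4). By (9), $\nu_q\supset u\wedge(B\cap E''^\perp)$. For $E''$ near $E'$ equality holds: $\nu_q$ has no common image, so it has the common kernel $E''$. Thus $\dim(B\cap E''^\perp)$ takes its largest value on an open set. Its generic value is also its smallest value, so it is constant.

Choose $z\in Y\setminus y\mathbb H$. Extend it to a local section of the bundle $B\cap E''^\perp$, and differentiate along $\exp(t\Phi)E'$ for $\Phi\in\mathfrak{sp}(W)$. This gives $\mathrm{pr}_{E'}\Phi z\in\mathrm{pr}_{E'}B$. Hence $B$ projects onto $E'$, and by constancy of rank it projects onto every $E''$. It follows that $B$ projects onto $W$. Therefore
$$B+y\mathbb H=(u\mathbb H)^\perp,\qquad Y+y\mathbb H=E^\perp. \tag{10}$$

Let $C$ be the real orthogonal complement of $Y$ in $E^\perp$. By (10), $\dim C\le3$. Suppose $0\ne c\in C$. Since $\dim_{\mathbb R}E^\perp\ge8$, we can choose $y$ orthogonal to $C+c\mathbb H$, which contradicts (10). So $Y=E^\perp$ and $B=(u\mathbb H)^\perp$.

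By (9), $L_1$ contains the whole sphere in $u\wedge(u\mathbb H)^\perp$. Both have dimension $4n-5$, so they coincide. The foliation is thus invariant under the stabilizer of $u\mathbb H$, which has cohomogeneity one. ∎

For the Grassmannians of 2-planes in rows 4 and 6, the normal vectors are conformal maps $E\to E^\perp$. Let $M_u$ be the set of planes containing a fixed unit vector $u$. It is a sphere or a complex projective space. The projection of a normal vector to $TM_u$ has half its squared length. So $M_u$ is transverse to all leaves, and $f|_{M_u}$ satisfies (1) with $\kappa^2$ halved. It therefore defines an isoparametric foliation of $M_u$ with the same multiplicities.

**Proposition 5.4.** *For $M=Gr_2^+(\mathbb R^{2n})$ in row 4 with $n$ odd, $v$ is linear.*

*Proof.* The induced foliation of $M_u=S^{2n-2}$ has $g$ distinct principal curvatures. Its hypersurfaces have odd dimension $2n-3\ge7$, so $g\le2$ by the theorems of Cartan and Münzner [Mü]. If $g=2$, the focal subspheres split $TS^{2n-1}$ into two subbundles of rank at least two. This is impossible when $2n-1\equiv1\pmod4$ [St, §27]. Hence $g=1$, and every vector of $V$ is linear. ∎

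**Proposition 5.5.** *For $M=Gr_2(\mathbb C^{2n})$ in row 6, and for $M=\mathrm{EIII}$ in row 7, $v$ is linear.*

*Proof.* Embed $M$ in $\mathbb P(V_{\omega_i})$, and let $h$ be the hyperplane class. We first show that, after exchanging $M_\pm$ if necessary,
$$m_-=1\quad\text{and}\quad M_-\text{ is Poincaré dual to }kh\text{ with }|k|\ge g. \tag{11}$$

*The Grassmannian.* The induced foliation of $M_u=\mathbb CP^{2n-2}$ is homogeneous [D, Theorem 7.4]. By [Tak], it consists of the tubes around a linear subspace ($g=1$) or around a smooth quadric ($g=2$).

In the second case, the bundle $u^\perp$ over $\mathbb CP^{2n-1}$ is isomorphic to its dual tensored with a line bundle. First Chern classes then give $(2n-1)\mid2$, which is false. So $g=1$, and $u^\perp$ splits into two complex subbundles. By Glover, Homer and Stong [GHS], any such splitting of $T\mathbb CP^{2n-1}$ has a summand of rank one. So $M_-$ meets each $M_u$ transversally in a hyperplane, which proves (11).

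*The space* EIII. Here $\chi(M)=27$, and by [TW],
$$H^*(M;\mathbb Q)=\mathbb Q[h,z]/\big(h(h^8-3z^2),\,R_{24}\big),\qquad\deg z=8,\quad\deg R_{24}=24 .$$
So $M$ has rational homotopy in degrees 2, 8, 17 and 23. By (2), $g(m_++m_-)=16$. Since $\chi(M)=\chi(M_+)+\chi(M_-)$, the multiplicities are not both even. Thus both are odd, say $m_-\le m_+$.

Let $N$ be a regular leaf. By Grove and Halperin [GH], the homotopy fibre of $N\to M$ is rationally $S^a\times S^b\times\Omega S^{a+b+1}$, where:

* $(a,b)=(m_-,m_+)$ if both singular leaves are orientable;
* $(a,b)=(1,2m_++1)$ and $m_-=1$ if just one of them, which we may take to be $M_+$, is nonorientable;
* $(a,b)=(3,3)$ if both are nonorientable.

Moreover, the connecting map from $\pi_{a+b+1}(M)\otimes\mathbb Q$ hits the generator of the loop space factor ([GH]; see also [DGK, §4]). Only two cases remain. Either both leaves are orientable and $g=1$, or $(m_-,m_+)=(1,7)$, $g=2$ and $M_+$ is nonorientable.

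In both cases $M_-$ is simply connected. The Euler class of its normal bundle comes from $M$, so it vanishes on the homotopy fibre of $M_-\to M$. That fibre therefore has rational homotopy in degrees $b$ and $16$, and the latter is hit by $\pi_{17}(M)$. Hence $M_-$ is rationally elliptic with equal even and odd homotopy ranks, and its even rational homotopy injects into that of $M$. The cohomology of such a space is generated by the duals of its even homotopy groups. So $H^*(M;\mathbb Q)\to H^*(M_-;\mathbb Q)$ is onto, and $[M_-]\ne0$.

If $m_->1$, the same argument gives $[M_+]\ne0$. The Poincaré duals of $M_\pm$ then have degrees at least 4 and total degree 18. Their product is zero because the leaves are disjoint. This contradicts the irreducibility of $h^8-3z^2$. Thus $m_-=1$ and $k\ne0$. If $M_+$ is nonorientable, then $H_1(M_+;\mathbb Z)=H_1(M\setminus M_-;\mathbb Z)=\mathbb Z/k$ has even order. This proves (11).

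*Conclusion in both cases.* Integrating (3) and using (2) gives
$$\mathrm{vol}(M_-)=\frac{\langle\rho,\mu\rangle}{2\pi}\,\mathrm{vol}(M).$$
The action of $Sp(n)$, respectively $F_4$, has $g=1$ and has a hyperplane section as a singular orbit. So $\mathrm{vol}(M_-)$ is $g$ times the volume of a hyperplane section. By (11) and Wirtinger's inequality, $M_-$ is a complex hypersurface of degree $g$.

For EIII, the complement of $M_-$ is then an affine variety of dimension 16. It cannot be homotopy equivalent to a closed 24-manifold, so the case $(1,7)$ is excluded. Hence $g=1$, and $M_-$ is a smooth hyperplane section $\{\langle\cdot,s\rangle=0\}$.

Since $g=1$, the function $1+f$ is given by a Hermitian form on $V_{\omega_i}$. It vanishes to second order along $M_-$. By polarization, the cone over $M_-$ is orthogonal for this form to all tangent spaces of the cone over $M$ at points over $M_-$. These tangent spaces span $V_{\omega_i}$, so the kernel of the form contains the hyperplane. The form is thus a multiple of $|\langle\cdot,s\rangle|^2$. Hence $F_v$ is a multiple of $F_sF_{\bar s}$. ∎

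## 6. Examples and proofs of the main theorems

**Proposition 6.1.** *Every space in list* (I) *carries an inhomogeneous isoparametric foliation.*

*Proof.* *The quadric.* We adapt the Clifford construction of [FKM]. Let $J_1,J_2$ be anticommuting orthogonal complex structures on $\mathbb R^{4n}$, and put
$$\phi(x\wedge y)=\langle J_1x,y\rangle^2+\langle J_2x,y\rangle^2 .$$
Then $|\nabla\phi|^2=8\phi(1-\phi)$. The zero set has codimension 2. The maximum set consists of the planes $x\wedge Jx$, with $J$ a unit combination of $J_1$ and $J_2$, and it has codimension $4n-3$.

*The spaces $SO(2n)/U(n)$ and $SU(2n)/Sp(n)$.* They can be written as $SO(2n-1)/U(n-1)$ and $SU(2n-1)/Sp(n-1)$. So they fibre over $S^{2n-2}$ and $\mathbb CP^{2n-2}$. The isotropy groups act irreducibly on the tangent spaces of the bases, so these maps are Riemannian submersions after scaling (compare [KS]). Pull back the tubes around a great circle, respectively around the standard complex quadric.

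*The space $E_6/F_4$.* Realize it as the orbit of the identity in the complex Albert algebra $\mathbb C^{27}$. The cone of elements of rank at most one contains a complex plane $\Pi$. Put $\phi(q)=|\mathrm{pr}_\Pi q|^2$.

For each unit $x\in\Pi$, the function $2|\langle q,x\rangle|^2-1$ is the function $f$ of a cohomogeneity one action of $Spin(10)U(1)$. Its singular orbits have codimensions 2 and 16. Since $\phi=\max_x|\langle\cdot,x\rangle|^2$, the gradient of $\phi$ at each point agrees with that of one of these functions. So $2\phi-1$ satisfies (1) with the same $\kappa$.

The zero set of $\phi$ has codimension 4, because zero is a regular value of every $\langle\cdot,x\rangle$. Also $\phi$ is a constant plus an eigenfunction with the same eigenvalue as before. Evaluating $\Delta\phi$ on the two extremal sets shows that their codimensions again add up to 18.

We now compare with Kollross's list [K].

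| Space | Multiplicities of the example | Multiplicities of the homogeneous foliations |
|---|---|---|
| $Gr_2^+(\mathbb R^{4n})$ | $(1,4n-4)$ | $(1,4n-3)$, $(4n-3,4n-3)$, $(2,4n-5)$, and $(6,7)$ if $n=4$ |
| $SO(2n)/U(n)$ | $(1,2n-4)$ | $(2n-3,2n-3)$, $(2,2n-5)$ |
| $SU(2n)/Sp(n)$ | $(1,2n-3)$ | $(1,4n-5)$, $(5,4n-9)$ |
| $E_6/F_4$ | $(3,13)$ | $(1,15)$, $(5,11)$ |

All the examples are therefore inhomogeneous. ∎

**Proof of Theorem B.** Exclude the exceptional foliation of $SU(3)$. By Proposition 4.3, after an inversion we may assume that $w$ is linear. By Propositions 4.4 and 5.2, the foliation is pulled back from a space $G/K$ in Table 1 outside row 5. In particular $G\ne E_7,E_8$.

If $G/K$ is a quaternionic Grassmannian of higher rank, Proposition 5.3 shows that the inverted foliation is pulled back from $\mathbb HP^{n-1}$. If $G/K$ is as in Proposition 5.4 or 5.5, then $v$ is linear too. By Lemma 5.1 its stabilizer has cohomogeneity one on $G/K$, so it is not conjugate to $K$. The inverted foliation is then pulled back from the other entry of the same row, which lies in (I). Every remaining entry of Table 1 is a sphere, a projective space or a space in (I). ∎

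**Proof of Theorem A.** First let $M=G/K$ with $G$ simple. If $M$ is not in (I), all its isoparametric foliations are homogeneous, by Lemma 5.1 and Propositions 5.2–5.5. If $M$ is in (I), apply Proposition 6.1.

Now let $M=G$. For $f=c+\langle pw,v\rangle$, the identity component of the isometry group preserving $f$ is $G_v^0\times G_w^0$. So a pull-back in Theorem B is homogeneous exactly when the foliation of $G/H$ is the orbit foliation of a subgroup of $G$. We go through the groups.

* All isoparametric foliations of $\mathbb CP^n$ and $\mathbb HP^n$, $n\ge2$, are homogeneous if and only if $n$ is even ([D, Theorem 7.4], [DG, Theorem 1.3]). This settles $SU(n)$ and $Sp(n)$ for $n\ge3$.
* Isoparametric foliations of even-dimensional spheres have at most three principal curvatures, so they are homogeneous by the theorems of Münzner and Cartan. Those of $\mathbb OP^2$ are homogeneous by [DMR]. This settles $F_4$, and $Spin(n)$ for odd $n\ne7$.
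* Proposition 6.1 gives inhomogeneous foliations of $E_6$, and of $Spin(2n)$ for $n\ge4$.
* In $G_2$, the connected stabilizer of a 2-plane in $\mathbb R^7$ is $U(2)$. It is not transitive on the hypersurfaces $S^1\times S^4\subset S^6$. In $Spin(7)$, the connected stabilizer of a 3-plane in $\mathbb R^8$ fixes its triple cross product. So it is not transitive on $S^2\times S^4\subset S^7$. Both groups therefore carry inhomogeneous foliations.
* The groups $E_7$ and $E_8$ carry no isoparametric foliation. ∎
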